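\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGSp}{PGSp}
\def\A{\mathbb A}\def\C{\mathbb C}\def\F{\mathbb F}
\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\g{\mathfrak g}\def\vv{\mathfrak v}\def\cc{\mathfrak c}
\def\WW{\mathsf W}\def\sa{\mathsf a}\def\MM{\mathcal M}\def\HH{\mathcal H}
\def\nc{\mathrm{nc}}\def\cusp{\mathrm{cusp}}\def\ST{\mathrm{ST}}

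\title[Sato-Tate for cusp forms on Chevalley groups]{A weighted vertical Sato-Tate law for cusp forms of arbitrary level on Chevalley groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be any split simple adjoint group over $\Q$. We show that the Satake parameters of the cusp forms on $G$, weighted by their Whittaker coefficients, equidistribute for the Sato-Tate measure as the level grows. The level is an arbitrary integer for the Borel, unipotent and principal congruence subgroups, and a squarefree integer for general parahoric subgroups. The main point is that the non-cuspidal part of the Kuznetsov formula is smaller than the cuspidal part by a power of the level. The proof uses no information on $L$-functions. It combines a decomposition of Poincar\'e series into $p$-adic types with amplification.
\end{abstract}

\maketitle
\tableofcontents

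\section{Introduction}

The Dirichlet characters to a given modulus are orthogonal, and this is why their values $\chi(\ell)$ at a fixed prime $\ell$ spread uniformly over the unit circle as the modulus grows. For a general reductive group, $\chi(\ell)$ is replaced by the Satake parameter of an automorphic representation, the uniform measure by the Sato-Tate measure, and the orthogonality of characters by the Kuznetsov formula. In the level aspect this formula is very convenient, since its Kloosterman terms disappear once the level is large. Its drawback is that it sees the entire automorphic spectrum. To say anything about cusp forms, one must show that the Eisenstein series carry a vanishing proportion of the weight.

This is known mostly in small rank. For $\GL_2$ it is due to Bruggeman~\cite{Bru} in the spectral aspect and to Knightly and Li~\cite{KL} in the level aspect. The spectral aspect for $\PGL_n$ is the subject of a conjecture of Zhou~\cite{Zh}; see~\cite{BBR} for $n=3$, \cite{GSW} for $n=4$, and~\cite{CLM} for related results on $\GSp_4$. Jana~\cite{Ja} treats $\PGL_n$ in the Archimedean conductor aspect, but either keeps the Eisenstein series or excludes them by a supercuspidal local condition. For holomorphic Siegel modular forms~\cite{KST} there is no continuous spectrum to remove.

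Our starting point is the work of Comtat~\cite{Com} on $\GSp_4$ in the level aspect. He proves a weighted Sato-Tate law for the whole spectrum, refines it to cusp forms for squarefree level, and raises the question of other levels. His method, like the treatment of $\GL_3$ at prime level in~\cite{BC}, is to compute the Whittaker coefficients of the Eisenstein series. These are ramified local integrals divided by Langlands-Shahidi $L$-functions on the line $\Re(s)=1$. For a general group neither factor is under control. In particular the lower bounds of Gelbart and Lapid~\cite{GL} are not uniform in the level, while for $E_8$ one would need good uniform bounds for the degree $56$ $L$-functions of cusp forms on $E_7$.

In this paper we remove the Eisenstein series for every Chevalley group, without computing their Whittaker coefficients. Let $G$ be a split simple adjoint group over $\Q$, for instance $\PGL_n$, $\PGSp_{2n}$ or $E_8$. Fix a non-zero smooth function $F$ on $G(\R)$ that transforms by a generic character under the maximal unipotent subgroup $U(\R)$ and has compact support modulo $U(\R)$. Given a subgroup $K(N)$ of level $N$, we give an automorphic representation $\pi$ the weight
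$$w_N(\pi)=c_N\sum_{\varphi}\Big|\int_{U(\R)\backslash G(\R)}W_\varphi(g)\overline{F(g)}\,dg\Big|^2 .$$
Here $\varphi$ runs over an orthonormal basis of $\pi^{K(N)}$ and $W_\varphi$ is its Whittaker coefficient. The constant $c_N$ is such that the whole spectrum has total weight $1$ for large $N$.

\begin{theorem}[Theorem~\ref{ThmNC}]
Let $K(N)$ satisfy Assumption~\ref{Ass}. This allows the Borel, unipotent and (suitably conjugated) principal congruence subgroups of any level $N$, as well as products of parahoric subgroups for squarefree $N$. There is $\delta>0$, depending only on $G$, such that the continuous and residual spectra together have weight
$$\int_{\Pi_\nc}w_N(\pi)\,d\pi\ll_F N^{-\delta}\qquad (N\to\infty).$$
\end{theorem}

Write $t_\ell(\pi)$ for the Satake parameter of $\pi$ at $\ell\nmid N$. Let $A_\pi(m)$ be the normalised Fourier coefficients of $\pi$, indexed by tuples $m$ of positive integers, and let $|m|$ be the product of the entries of $m$ (see \S\ref{Satake}).

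\begin{theorem}[Theorem~\ref{ThmST}]
Let $K(N)$ satisfy Assumption~\ref{Ass}. There is $\delta>0$, depending only on $G$, such that as $N\to\infty$
$$\sum_{\pi\ \mathrm{cuspidal}}w_N(\pi)A_\pi(m)\overline{A_\pi(m')}=\mathbf 1_{m=m'}+O_F(N^{-\delta})$$
for all $m,m'$ coprime to $N$ with $|m|,|m'|\le N^\delta$. For every prime $\ell$ and every continuous function $g$ of the Satake parameter,
$$\lim_{\substack{N\to\infty\\ \ell\nmid N}}\ \sum_{\pi\ \mathrm{cuspidal}}w_N(\pi)\,g(t_\ell(\pi))=\int g\,d\mu_\ST .$$
\end{theorem}

\begin{remark}
(1) The weight vanishes on non-generic representations. So for all large $N$ prime to $\ell$ we obtain globally generic cusp forms of level $K(N)$ whose Satake parameter at $\ell$ is close to any prescribed tempered one.

(2) The forms need not be spherical at infinity. If $F$ is the integral over $U(\R)$ of a left translate of a spherical test function, the weight takes the form $h(\nu_\pi)\sum_\varphi|W_\varphi(\mathsf t)|^2$ used in~\cite{Com}, with $h$ the squared modulus of a spherical transform.
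\end{remark}

The proof rests on an observation of Lindenstrauss and Venkatesh~\cite{LV}. A non-cuspidal $\pi$ is induced from a maximal Levi subgroup, whose centre acts through a Hecke character $\chi|\cdot|^z$. This forces a coordinate of $t_\ell(\pi)$ to be $\chi_\ell(\ell)\ell^{-z}$ for every $\ell\nmid N$, which is atypical for the Sato-Tate measure. Using many primes $\ell$, as Finis and Lapid~\cite{FL} do for the Weyl law at fixed level, we show that each single $\chi$ accounts for a weight $O(N^{-\delta})$.

The difficulty specific to the level aspect is that $\delta$ is tiny, whereas up to $N$ characters $\chi$ can occur. We overcome it by a local construction. We cut the Poincar\'e series of level $N$ into orthogonal pieces, according to the irreducible representations of a parahoric subgroup chosen in terms of the level. Each piece still has no Kloosterman terms, and most pieces are compatible with very few $\chi$. The parahoric subgroup does not in general contain $K(N)$, so the orthogonality of the pieces is not formal. We derive it from a form of Rodier's compact approximation of Whittaker models~\cite{Ro}.

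The method needs a certain element of the dual Lie algebra, attached to $K(N)$, to be generically regular semisimple. This can fail for congruence subgroups attached to larger parabolic subgroups, and we treat those only at primes that divide $N$ exactly once. Thus for $\GSp_4$ we answer the question of~\cite{Com} for the Borel subgroup, but not for the Siegel, Klingen and paramodular subgroups.

\section{Notations and preliminaries}

We regard $G$ as a Chevalley group scheme over $\Z$, of rank $n$ and with Lie algebra $\g$. Let $B=TU$ and $B^-=TU^-$ be opposite Borel subgroups, $\WW$ the Weyl group, and $\Delta$ the set of simple roots. For a root $\alpha$, let $\hgt\alpha$ be its height, $x_\alpha$ the root subgroup and $e_\alpha\in\g$ the root vector. As $G$ is adjoint, the fundamental coweights $\varpi_\beta^\vee$ ($\beta\in\Delta$) and their sum $\rho^\vee$ are cocharacters of $T$. Put
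$$\MM=\bigcup_{\beta\in\Delta}\WW\varpi^\vee_\beta .$$
Each $\mu\in\MM$ defines a maximal parabolic subgroup $P_\mu=M_\mu V_\mu$, where $M_\mu$ centralises $\mu$ and the roots of $V_\mu$ are those positive on $\mu$. We write $\vv_\mu$ for the Lie algebra of $V_\mu$, and $V_\mu^-$, $\vv^-_\mu$ for the opposite objects.

Let $v$ be the $p$-adic valuation, with $v(p)=1$. For $y\in X_*(T)\otimes\R$, the parahoric subgroup $\mathcal P_y\subset G(\Q_p)$ is generated by $T(\Z_p)$ and the $x_\alpha(a)$ with $v(a)+\alpha(y)\ge0$.

The letters $C,c,\kappa,\eta$, with or without indices, denote positive constants depending only on $G$ unless they are defined otherwise. Implied constants may also depend on $F$.

\subsection{Poincar\'e series}
Let $\theta$ be the standard character of $\A/\Q$, and define a character of $U(\A)$ by $\psi(\prod_\alpha x_\alpha(a_\alpha))=\theta(\sum_{\alpha\in\Delta}a_\alpha)$. We give $U(\Q)\backslash U(\A)$, $U(\Z_p)$ and $G(\Z_p)$ volume $1$. The Whittaker coefficient of an automorphic form $\varphi$ is
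$$W_\varphi(g)=\int_{U(\Q)\backslash U(\A)}\varphi(ug)\overline{\psi(u)}\,du .$$
A \emph{test function}, local or global, is a smooth function $\Phi$ on $G$ with $\Phi(ug)=\psi(u)\Phi(g)$ and compact support modulo $U$. Inner products with test functions are taken over $U\backslash G$. For a global test function the Poincar\'e series
$$P_\Phi(g)=\sum_{\gamma\in U(\Q)\backslash G(\Q)}\Phi(\gamma g)$$
is smooth and compactly supported on $G(\Q)\backslash G(\A)$, and $\langle\varphi,P_\Phi\rangle=\langle W_\varphi,\Phi\rangle$.

We write Langlands' spectral decomposition~\cite{MW} as an integral $\int_\Pi d\pi$, where $\Pi=\Pi_\cusp\sqcup\Pi_\nc$. The set $\Pi_\cusp$ lists the irreducible summands of the cuspidal spectrum, with the counting measure. The set $\Pi_\nc$ consists of the irreducible summands of the residual spectrum and of the representations unitarily induced from the discrete spectra of proper Levi subgroups. Vectors in the latter are identified with their Eisenstein series. Parseval's identity reads
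\begin{equation}\label{Parseval}
\|P_\Phi\|^2=\int_\Pi\|\Phi\|_\pi^2\,d\pi,\qquad \|\Phi\|^2_\pi:=\sum_\varphi|\langle W_\varphi,\Phi\rangle|^2,
\end{equation}
where $\varphi$ runs over an orthonormal basis of $\pi$. Each $\|\cdot\|_\pi$ satisfies the triangle inequality.

\subsection{Satake parameters}\label{Satake}
Let $\hat T\subset\hat G$ be the complex dual groups. If $\pi$ is unramified at $\ell$, its Satake parameter $t_\ell(\pi)$ lies in the compact set $\mathcal Y_\ell\subset\hat T/\WW$ of parameters of unitary unramified representations. For $t\in\mathcal Y_\ell$ the elements $\bar t$ and $t^{-1}$ are $\WW$-conjugate. The Sato-Tate measure $\mu_\ST$ is the image of the Haar probability measure of a maximal compact subgroup of $\hat G$. The irreducible characters $\mathrm{ch}_\lambda$ of $\hat G$ are orthonormal for $\mu_\ST$.

For a dominant cocharacter $\lambda$, let $\Phi_{\ell,\lambda}$ be the right-$G(\Z_\ell)$-invariant test function supported on $U\lambda(\ell)G(\Z_\ell)$ and equal to $\ell^{-\langle\rho,\lambda\rangle}$ at $\lambda(\ell)$. These functions are orthonormal. By the Casselman-Shalika formula~\cite{CS}, an unramified Whittaker function $W$ with parameter $t$ satisfies
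\begin{equation}\label{CSf}
\langle W,\Phi_{\ell,\lambda}\rangle=\mathrm{ch}_\lambda(t)\,\langle W,\Phi_{\ell,0}\rangle .
\end{equation}
For a tuple $m=(m_\beta)_{\beta\in\Delta}$ of positive integers coprime to $N$, put
$$|m|=\prod_\beta m_\beta,\qquad \lambda_\ell(m)=\sum_\beta v_\ell(m_\beta)\varpi_\beta^\vee,\qquad A_\pi(m)=\prod_\ell \mathrm{ch}_{\lambda_\ell(m)}(t_\ell(\pi)).$$
A \emph{Hecke polynomial of height at most $H$} is a function $a(\pi)=\sum_{|m|\le H}a_mA_\pi(m)$. We set $\|a\|^2=\sum|a_m|^2$. This is the mean square of $a$ when the $t_\ell$ are independent with law $\mu_\ST$.

\subsection{Miscellaneous lemmas}
Let $f\in\g^*$ take the value $1$ on $e_\alpha$ for $\alpha\in\Delta$, and vanish on all other weight spaces of $\g$.

\begin{lemma}\label{stab}
For every prime $p$, the stabiliser of $f$ in $U(\F_p)$ is trivial.
\end{lemma}
\begin{proof}
Suppose $f\circ\Ad(u)=f$, and write $u=b_1wb_2$ with $b_i\in B^-(\F_p)$ and $w\in\WW$. Since $f$ vanishes on $\mathfrak b^-$, the form $f\circ\Ad(b_1)$ vanishes on $\Ad(w)\mathfrak b^-$. If $w\ne1$, this space contains $e_\alpha$ for some $\alpha\in\Delta$. But $\Ad(b_1)e_\alpha\in\F_p^\times e_\alpha+\mathfrak b^-$, so $f$ does not vanish on it. Hence $w=1$ and $u\in U\cap B^-=\{1\}$.
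\end{proof}

\begin{lemma}\label{sublevel}
Let $Q\in\Z[c_1,\dots,c_e]$ be non-zero. There are $C,\eta>0$, depending only on $Q$, such that $\Vol\{c\in\Z_p^e: v(Q(c))\ge j\}\le Cp^{-\eta j}$ for all primes $p$ and real $j\ge0$.
\end{lemma}
\begin{proof}
This is clear for constants. Otherwise we may assume that $Q$ has degree $b\ge1$ in $c_e$, with leading coefficient $Q_1(c_1,\dots,c_{e-1})$. The set where $v(Q_1)\ge j/2$ is handled by induction on $e$. Outside it, $v(Q)\ge j$ forces $c_e$ to be within $p^{-j/2b}$ of one of the $b$ roots.
\end{proof}

For $\mu\in\MM$ and $X\in\g^*$ vanishing on $\vv_\mu$, let $D_\mu(X)$ be the determinant of the matrix $(\langle X,[e_\alpha,e_{-\alpha'}]\rangle)$, where $\alpha,\alpha'$ run over the roots of $V_\mu$.

\begin{lemma}\label{disc}
There is a $G$-invariant polynomial $D$ on $\g^*$, with integer coefficients, that has the following properties.
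\begin{enumerate}
\item Over $\C$, $D(X)\ne0$ if and only if the Killing form identifies $X$ with a regular semisimple element.
\item For each $\mu\in\MM$, the restriction of $D$ to $\vv_\mu^\perp$ is $D_\mu$ times a polynomial with integer coefficients.
\item If $D(X)\neq0$ for some $X\in\g^*(\F_p)$, then $p$ is odd, the Killing form is non-degenerate modulo $p$, and $X$ is regular semisimple with a maximal torus as its centraliser.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify $\g^*$ with $\g$ over $\Q$, and let $D_0(X)$ be the coefficient of $Z^n$ in $\det(Z-\ad X)$. It satisfies (1). The space $\vv_\mu^\perp$ becomes $\mathfrak p=\operatorname{Lie}P_\mu$, and $D_\mu$ becomes a non-zero multiple of $\det(\ad X|\vv_\mu)$. For $X\in\mathfrak p$ the characteristic polynomial of $\ad X$ is the product of those on $\vv_\mu$, $\mathfrak p/\vv_\mu$ and $\g/\mathfrak p$, and the middle one is divisible by $Z^n$. So $D_\mu$ divides $D_0|_{\mathfrak p}$ over $\Q$. Property (3) holds for $D_0$ and all large $p$, see~\cite{St}. We take for $D$ a sufficiently divisible integer multiple of $D_0$; it vanishes identically modulo the remaining primes.
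\end{proof}

\section{Equidistribution over the whole spectrum}

\begin{assumption}\label{Ass}
We have $K(N)=\prod_pK_p$ with $K_p=G(\Z_p)$ for $p\nmid N$. For $p^k\,\|\,N$ the group $K_p$ is one of the following, the choice being allowed to depend on $p$.
\begin{itemize}
\item[(B)] $K_p=\{g\in G(\Z_p): g\bmod p^k\in B\}$, with $k\ge2$.
\item[(U)] $K_p=\{g\in G(\Z_p): g\bmod p^k\in U\}$.
\item[(C)] $K_p=\rho^\vee(p^{-k})\,\{g\in G(\Z_p): g\equiv1\bmod p^k\}\,\rho^\vee(p^k)$.
\item[(P)] $k=1$, and $K_p\neq G(\Z_p)$ is a parahoric subgroup containing the standard Iwahori subgroup, such that $\psi$ is trivial on $U(\Q_p)\cap K_p$.
\end{itemize}
\end{assumption}

The Borel subgroup of level $p$ falls under (P). The conjugation in (C) amounts to weighting a form of principal level by its first Fourier coefficient.

In all cases there is a test function $\Phi_{K_p}$ supported on $UK_p$ and equal to $1$ on $K_p$. We put
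\begin{equation}\label{weight}
\Phi_0=F\otimes\bigotimes_p\Phi_{K_p},\qquad w_N(\pi)=\frac{\|\Phi_0\|_\pi^2}{\|\Phi_0\|^2}.
\end{equation}
This is the weight described in the introduction.

We need the Kuznetsov formula for functions with somewhat larger support. Define
\begin{equation}\label{defs}
s=k/2\ \text{ in case (B)},\qquad s=k\ \text{ in cases (U) and (C)},
\end{equation}
and in these cases put $\Omega_p=\mathcal P_{s\rho^\vee}K_p$. In case (P) put $\Omega_p=K_p$. We call a test function \emph{admissible} if it has the form
$$\Phi=F'\otimes\Phi_N\otimes\bigotimes_{\ell\nmid N}\Phi_{\ell,0},$$
where $F'$ is supported in the support of $F$, and $\Phi_N$ is supported in $\prod_{p\mid N}U(\Q_p)\Omega_p$. Then $\|\Phi\|_\pi=0$ unless $\pi$ is unramified at all $\ell\nmid N$.

\begin{proposition}\label{Kuz}
There is $\kappa>0$ such that, if $N$ is large in terms of $F$, then
$$\int_\Pi|a(\pi)|^2\,\|\Phi\|_\pi^2\,d\pi=\|a\|^2\,\|\Phi\|^2$$
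for all admissible $\Phi$ and all Hecke polynomials $a$ of height at most $N^\kappa$.
\end{proposition}
\begin{proof}
Let $\Phi^m$ be obtained from $\Phi$ by replacing each $\Phi_{\ell,0}$ with $\Phi_{\ell,\lambda_\ell(m)}$. By~\eqref{CSf}, and~\eqref{Parseval} applied to $\sum\bar a_m\Phi^m$, it is enough to prove $\langle P_{\Phi^m},P_{\Phi^{m'}}\rangle=\langle\Phi^m,\Phi^{m'}\rangle$ for $|m|,|m'|\le N^\kappa$. Unfolding and the Bruhat decomposition give
$$\langle P_{\Phi^m},P_{\Phi^{m'}}\rangle=\sum_\gamma\int_{U_\gamma(\Q)\backslash G(\A)}\Phi^m(\gamma g)\overline{\Phi^{m'}(g)}\,dg,$$
where $\gamma$ runs over the rational points of the normaliser of $T$ and $U_\gamma=U\cap\gamma^{-1}U\gamma$. The term $\gamma=1$ is $\langle\Phi^m,\Phi^{m'}\rangle$. Suppose the term of some $\gamma\ne1$ is non-zero, and let $w$ be the image of $\gamma$ in $\WW$.

Integrating first over $U_\gamma$, we see that $\psi(\gamma u\gamma^{-1})=\psi(u)$ on $U_\gamma(\A)$. If $w=1$, this gives $\alpha(\gamma)=1$ for all $\alpha\in\Delta$ and hence $\gamma=1$. So $I=\{\alpha\in\Delta:w\alpha>0\}$ is a proper subset of $\Delta$, and the same condition gives $wI\subset\Delta$. Let $w_I$ be the longest element of the subgroup generated by the reflections in $I$. Then $ww_I$ makes the roots in $I$ negative. For $\beta\in\Delta\setminus I$ we have $ww_I\beta\in w\beta+\Z wI$, and $w\beta$ has a negative coefficient at a simple root outside $wI$. So $ww_I\beta<0$ as well, and $ww_I$ is the longest element $w_0$.

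Fix $\beta\in\Delta\setminus I$ and a positive multiple $\varpi$ of the corresponding fundamental weight that lies in the root lattice. Let $\mathcal V$ be the Weyl module over $\Z$ of highest weight $\varpi$, let $\xi$ be its highest weight vector, and let $\xi^*$ be the coordinate along its lowest weight vector. The function $\mathsf c(g)=\xi^*(g\xi)$ is bi-$U$-invariant. Since $w\varpi=w_0\varpi$, we have $\mathsf c(\gamma)\in\Q^\times$.

We claim that
\begin{equation}\label{modulus}
|\mathsf c(g)|_p\le p^{-k/2}\qquad\text{for } g\in\Omega_p\Omega_p^{-1},\ p^k\,\|\,N.
\end{equation}
A matrix entry of an element of $\mathcal P_y$ from weight $\nu$ to weight $\nu'$ has valuation at least $\langle\nu-\nu',y\rangle$, as one checks on generators. In case (P) we have $K_p=\mathcal P_y$ with $y\ne0$ dominant. As $G$ is simple, $\langle\varpi-w_0\varpi,y\rangle>0$, so $\mathsf c(g)\in p\Z_p$. In the other cases, let $\Gamma=\mathcal P_{s\rho^\vee}$ and $q=p^{\lceil k/2\rceil}$. For $g_1,g_2\in\Gamma$ we get
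$$g_2\xi\in\Z_p\xi+q\mathcal V_{\Z_p},\qquad \xi^*(g_1\mathcal V_{\Z_p})\subset\Z_p,\qquad\xi^*(g_1\xi)\in q\Z_p .$$
In cases (B) and (U) the group $K_p$ preserves $\Z_p\xi+q\mathcal V_{\Z_p}$, and in case (C) it lies in $\Gamma$. Thus $\mathsf c(\Gamma K_p\Gamma)\subset q\Z_p$, which proves~\eqref{modulus}.

Now $\gamma=(\gamma g)g^{-1}$, with $\gamma g$ and $g$ in the supports of $\Phi^m$ and $\Phi^{m'}$. Hence $|\mathsf c(\gamma)|_\infty\ll1$ and $\prod_{\ell\nmid N}|\mathsf c(\gamma)|_\ell\le(|m||m'|)^C$. The product formula gives $1\ll N^{2C\kappa-1/2}$, which is false for $\kappa=1/(8C)$ and $N$ large.
\end{proof}

From now on $N$ is large in terms of $F$. Taking $\Phi=\Phi_0$ and polarising, we obtain the following.

\begin{theorem}\label{ThmWhole}
For $m,m'$ coprime to $N$ with $|m|,|m'|\le N^\kappa$ we have
$$\int_\Pi w_N(\pi)A_\pi(m)\overline{A_\pi(m')}\,d\pi=\mathbf 1_{m=m'}.$$
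\end{theorem}

\section{The non-cuspidal spectrum}

\subsection{General framework}
Let $\pi\in\Pi_\nc$. It is a subquotient of a representation induced from a proper parabolic subgroup and an automorphic representation of its Levi subgroup, not necessarily unitary. This holds by definition for the continuous spectrum, and by~\cite{La} for the residual spectrum. Inducing in stages, we find $\beta\in\Delta$ such that $\pi$ is a subquotient of a representation (normalised) induced from $P_{\varpi_\beta^\vee}$, where $\varpi_\beta^\vee(a)$ acts on the inducing representation by a quasi-character of $\Q^\times\backslash\A^\times$. We write this quasi-character as
$$\omega_\pi=\chi_\pi|\cdot|^{z_\pi},\qquad\chi_\pi\text{ of finite order},\quad z_\pi\in\C .$$
The character $\chi_\pi$ is determined by its restriction to $\prod_p\Z_p^\times$. We fix these choices so that $\beta$ and $\chi_\pi$ are constant, and $z_\pi$ is continuous, along each family of Eisenstein series. The following lemma is all we use about $\Pi_\nc$.

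\begin{lemma}\label{central}
Let $\pi\in\Pi_\nc$ and let $\beta$ be as above.
\begin{enumerate}
\item If $\nu$ is the infinitesimal character of $\pi_\infty$, then $z_\pi=\langle\nu,\mu\rangle$ for some $\mu\in\WW\varpi_\beta^\vee$.
\item If $\pi_\ell$ is unramified, then so is $\omega_{\pi,\ell}$, and $\omega_{\pi,\ell}(\ell)=\mu(t_\ell(\pi))$ for some $\mu\in\WW\varpi^\vee_\beta$.
\item Suppose $\pi_p$ contains an irreducible representation $\tau$ of $\Gamma=\mathcal P_y$. Then for some $\mu\in\MM$ there is a non-zero vector in $\tau$ that is fixed by $\Gamma\cap V_\mu$ and on which $\mu(a)$ acts by $\chi_\pi(a)$ for all $a\in\Z_p^\times$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (1) and (2) express the compatibility of infinitesimal characters and of cuspidal supports with normalised induction. For (3), the Iwasawa decomposition gives $G(\Q_p)=B(\Q_p)\WW\Gamma$. By Mackey's formula, $\tau$ has a non-zero $(\Gamma\cap P_\mu)$-equivariant map to a Weyl conjugate of the inducing representation, for some $\mu\in\WW\varpi_\beta^\vee$. On the target $\Gamma\cap V_\mu$ acts trivially and $\mu(a)$ acts by $\chi_\pi(a)$. The claim follows by complete reducibility.
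\end{proof}

\subsection{The contribution of one character}
We first build a function of mean zero that detects the condition in Lemma~\ref{central}(2), whether or not the parameter is tempered. The idea comes from~\cite{LV} and~\cite{FL}.

\begin{lemma}\label{detector}
Fix $\beta\in\Delta$. There are $\varepsilon>0$, a finite set $\Lambda$ of non-zero dominant cocharacters, and functions $g_\zeta=\sum_{\lambda\in\Lambda}b_\lambda(\zeta)\mathrm{ch}_\lambda$ for $\zeta\in\C^\times$, with $|b_\lambda(\zeta)|\le C$, that have the following property. If $t\in\mathcal Y_\ell$ for some $\ell$, and $\mu(t)=\zeta e^{u}$ for some $\mu\in\WW\varpi_\beta^\vee$ and $|u|\le\varepsilon$, then $g_\zeta(t)\ge1$.
\end{lemma}
\begin{proof}
Write
$$Q_t(Z)=\prod_{\mu\in\WW\varpi_\beta^\vee}(Z-\mu(t))=\sum_{j=0}^{J}q_j(t)Z^j,$$
and define $\WW$-invariant Laurent polynomials in $t$ by
$$E_\zeta(t)=\frac{Q_t(\zeta)\,Q_{t^{-1}}(\bar\zeta)}{\sum_{j=0}^J|\zeta|^{2j}},\qquad\Sigma(t)=\sum_{j=0}^J q_j(t)q_j(t^{-1}).$$
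They lie in a bounded subset of a fixed finite-dimensional space. On $\mathcal Y_\ell$ we have $q_j(t^{-1})=\overline{q_j(t)}$, so both are non-negative there. The mean $e(\zeta)=\int E_\zeta\,d\mu_\ST$ extends to a continuous positive function on $\mathbb P^1(\C)$, because $q_J=1$ and $t\mapsto Q_t(\zeta)$ is never the zero polynomial. Hence $e(\zeta)\ge 2c$ for some $c>0$.

Put $\varepsilon'=(e^{J\varepsilon}-1)^2$, and choose $\varepsilon$ so small that $\varepsilon'\int\Sigma\,d\mu_\ST\le c$. For $t$ as in the statement we have $Q_t(\zeta)=\sum_jq_j(t)\zeta^j(1-e^{ju})$, so $E_\zeta(t)\le\varepsilon'\Sigma(t)$ by Cauchy-Schwarz. Therefore
$$g_\zeta=\frac1c\Big(e(\zeta)-E_\zeta+\varepsilon'\Sigma-\varepsilon'\int\Sigma\,d\mu_\ST\Big)$$
satisfies $g_\zeta(t)\ge1$. It has mean zero, so it does not involve the trivial character.
\end{proof}

\begin{proposition}\label{onechar}
There is $\kappa_1>0$ such that the following holds with $L=N^{\kappa_1}$. Let $\Phi$ be admissible with Archimedean component $F$, and let $R\ge1$. Then
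\begin{equation}\label{tail}
\int_{\pi\in\Pi_\nc,\ |z_\pi|>R}\|\Phi\|_\pi^2\,d\pi\ll R^{-2}\|\Phi\|^2,
\end{equation}
and, uniformly in the character $\chi$,
\begin{equation}\label{amp}
\int_{\pi\in\Pi_\nc,\ \chi_\pi=\chi,\ |z_\pi|\le R}\|\Phi\|_\pi^2\,d\pi\ll\frac{R^2(\log L)^3}{L}\|\Phi\|^2 .
\end{equation}
\end{proposition}
\begin{proof}
We may treat each $\beta$ separately. By Lemma~\ref{central}(1), $z_\pi$ is a root of the monic polynomial $\prod_\mu(Z-\langle\nu,\mu\rangle)$. Its coefficients are $\WW$-invariant in $\nu$, so they are the eigenvalues $\mathsf z_j(\pi)$ of fixed elements $\mathsf z_j$ of the centre of the enveloping algebra. Hence $|z_\pi|^2\ll1+\sum_j|\mathsf z_j(\pi)|^2$. If $\mathsf z_j^*$ is the formal adjoint, then $|\mathsf z_j(\pi)|\,\|\Phi\|_\pi=\|\mathsf z_j^*\Phi\|_\pi$. The function $\mathsf z_j^*\Phi$ is admissible and has norm $\ll\|\Phi\|$. Proposition~\ref{Kuz} with $a=1$ now gives~\eqref{tail}.

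For~\eqref{amp}, cover the disc $|z|\le R$ by $O(R^2\log^2L)$ discs of radius $\varepsilon/\log 2L$. Let $z_0$ be the centre of one of them. The set $\mathcal L$ of primes $\ell\in[L,2L]$ not dividing $N$ has $\gg L/\log L$ elements. Put $\zeta_\ell=\chi_\ell(\ell)\ell^{-z_0}$ and
$$a(\pi)=\frac1{|\mathcal L|}\sum_{\ell\in\mathcal L}g_{\zeta_\ell}(t_\ell(\pi)).$$
This is a Hecke polynomial of height at most $(2L)^C$, which is at most $N^\kappa$ if $\kappa_1$ is small. As $0\notin\Lambda$, we have $\|a\|^2\ll1/|\mathcal L|$. By Lemmas~\ref{central}(2) and~\ref{detector}, $a(\pi)\ge1$ whenever $\chi_\pi=\chi$ and $z_\pi$ lies in the chosen disc. By Proposition~\ref{Kuz} and positivity, this disc contributes $\ll L^{-1}(\log L)\|\Phi\|^2$.
\end{proof}

\subsection{Separating the characters}
If case (P) holds at every $p\mid N$, then only $\chi=1$ contributes to $w_N$ by Lemma~\ref{central}(3), and Proposition~\ref{onechar} is all we need. In general there are far too many characters to sum~\eqref{amp} over them. The remedy is the following local statement, whose proof we postpone to Section~\ref{Local}.

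\begin{proposition}\label{decomp}
There are $C,\eta>0$, depending only on $G$, with the following property. For each $p\mid N$ there is a finite orthogonal decomposition $\Phi_{K_p}=\sum_\tau\Phi_\tau$ into test functions, and there are finite sets $S(\tau)$ of characters of $\Z_p^\times$, such that
\begin{enumerate}
\item $\Phi_\tau$ is supported in $U(\Q_p)\Omega_p$;
\item if $\pi\in\Pi_\nc$ and $\|\Phi_\tau\otimes\Phi'\|_\pi\ne0$ for some test function $\Phi'$ away from $p$, then the restriction of $\chi_\pi$ to $\Z_p^\times$ lies in $S(\tau)$;
\item $\sum_\tau|S(\tau)|^\eta\,\|\Phi_\tau\|^2\le C\,\|\Phi_{K_p}\|^2$.
\end{enumerate}
\end{proposition}

\section{Equidistribution over the cuspidal spectrum}

\begin{theorem}\label{ThmNC}
Under Assumption~\ref{Ass}, there is $\delta>0$ depending only on $G$ such that $\int_{\Pi_\nc}w_N(\pi)\,d\pi\ll_FN^{-\delta}$ as $N\to\infty$.
\end{theorem}
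\begin{proof}
Applying Proposition~\ref{decomp} at every $p\mid N$ gives an orthogonal decomposition $\Phi_0=\sum_{\boldsymbol\tau}\Phi_{\boldsymbol\tau}$, indexed by tuples $\boldsymbol\tau=(\tau_p)_{p\mid N}$. Every partial sum is admissible. Let $S(\boldsymbol\tau)=\prod_pS(\tau_p)$, viewed as a set of finite order characters of $\Q^\times\backslash\A^\times$ unramified outside $N$. By Proposition~\ref{decomp}(2) and Lemma~\ref{central}(2), for $\pi\in\Pi_\nc$ we have
\begin{equation}\label{vanish}
\|\Phi_{\boldsymbol\tau}\|_\pi=0\quad\text{unless}\quad\chi_\pi\in S(\boldsymbol\tau).
\end{equation}
Let $R=L^{1/4}$. Write $\Phi_0=\Phi^\sharp+\Phi^\flat$, where $\Phi^\sharp$ collects the terms with $|S(\boldsymbol\tau)|\le R$. By Propositions~\ref{Kuz} and~\ref{decomp}(3),
$$\int_\Pi\|\Phi^\flat\|_\pi^2\,d\pi=\|\Phi^\flat\|^2\le R^{-\eta}\Big(\prod_{p\mid N}C\Big)\|\Phi_0\|^2\ll_\epsilon N^\epsilon R^{-\eta}\|\Phi_0\|^2 .$$
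For each $\chi$, let $\Phi^\chi$ be the sum of those terms of $\Phi^\sharp$ for which $\chi\in S(\boldsymbol\tau)$. By~\eqref{vanish}, $\|\Phi^\sharp\|_\pi=\|\Phi^\chi\|_\pi$ when $\chi_\pi=\chi$. By orthogonality,
$$\sum_\chi\|\Phi^\chi\|^2\le R\,\|\Phi_0\|^2 .$$
We apply~\eqref{tail} to $\Phi^\sharp$, and~\eqref{amp} to each $\Phi^\chi$. Altogether
$$\int_{\Pi_\nc}w_N(\pi)\,d\pi\ll_\epsilon N^\epsilon R^{-\eta}+R^{-2}+R^3L^{-1}(\log L)^3 .$$
Since $L=R^4=N^{\kappa_1}$, the result follows.
\end{proof}

\begin{theorem}\label{ThmST}
Under Assumption~\ref{Ass}, there is $\delta>0$ depending only on $G$ such that as $N\to\infty$
\begin{equation}\label{orth}
\sum_{\pi\in\Pi_\cusp}w_N(\pi)A_\pi(m)\overline{A_\pi(m')}=\mathbf 1_{m=m'}+O_F(N^{-\delta})
\end{equation}
for $m,m'$ coprime to $N$ with $|m|,|m'|\le N^\delta$. If $\ell_1,\dots,\ell_e$ are distinct primes and $g$ is continuous on $(\hat T/\WW)^e$, then
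$$\sum_{\pi\in\Pi_\cusp}w_N(\pi)\,g\big(t_{\ell_1}(\pi),\dots,t_{\ell_e}(\pi)\big)\longrightarrow\int g\,d\mu_\ST^{\otimes e}$$
as $N\to\infty$ through integers coprime to $\ell_1\cdots\ell_e$.
\end{theorem}
\begin{proof}
The product $a(\pi)=A_\pi(m)A_\pi(m')$ is a Hecke polynomial of height at most $(|m||m'|)^C$, and $\|a\|\le(|m||m'|)^C$ by the Weyl dimension formula. Let $\delta_0$ be the exponent in Theorem~\ref{ThmNC}. If $\delta$ is small, then Cauchy-Schwarz and Proposition~\ref{Kuz} give
$$\int_{\Pi_\nc}w_N(\pi)|a(\pi)|\,d\pi\ll N^{-\delta_0/2}\|a\|\le N^{-\delta}.$$
Subtracting the non-cuspidal part from Theorem~\ref{ThmWhole} yields~\eqref{orth}.

Taking $m'=(1,\dots,1)$ proves the second assertion when $g$ is a linear combination of products of characters. These functions form an algebra that separates the points of the compact set $\prod_i\mathcal Y_{\ell_i}$ and is stable under complex conjugation there. The weights are non-negative and have sum at most $1$, so the Stone-Weierstrass theorem completes the proof.
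\end{proof}

\section{The ramified places}\label{Local}

It remains to prove Proposition~\ref{decomp}. In case (P) we do not decompose $\Phi_{K_p}$ and take $S=\{1\}$; property (2) is then Lemma~\ref{central}(3) with $\tau$ trivial. We turn to the other three cases. In this section algebraic groups are identified with their groups of $\Q_p$-points.

\subsection{Filtrations}
Let $s\ge1$ be real, and put
$$r=s-1,\qquad\Gamma=\mathcal P_{s\rho^\vee}.$$
The \emph{level} of $H+\sum a_\alpha e_\alpha\in\g$, with $H\in\mathfrak t$, is the minimum of $v(H)$ and the numbers $v(a_\alpha)+s\hgt\alpha$. Let $\g_l$ be the lattice of elements of level at least $l$. Let $G_0=\Gamma$. For $l>0$ let $G_l$ be generated by the $x_\alpha(a)$ with $ae_\alpha\in\g_l$ and by the elements of $T(\Z_p)$ congruent to $1$ modulo $p^{\lceil l\rceil}$. The index $l+$ means $l+\epsilon$ for small $\epsilon>0$. For a subgroup $H$ we write $H_l=H\cap G_l$.

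These are Moy-Prasad filtrations~\cite{MP}, and we use the following standard properties, for $l,l'>0$.
\begin{itemize}
\item[(F1)] $G_l$ is normal in $\Gamma$. Each element of $G_l$ is uniquely a product, in any fixed order, of elements of $G_l$ lying in $T$ and in the root subgroups. Thus it has coordinates in $\g_l$. Likewise $U_0$ is the product of its root subgroups.
\item[(F2)] If $l\le l'\le2l$, coordinates give a $\Gamma$-equivariant isomorphism $G_l/G_{l'}\simeq\g_l/\g_{l'}$.
\item[(F3)] If $g\in G_l$ and $g'\in G_{l'}$ have coordinates $Y$ and $Y'$, then $gg'g^{-1}g'^{-1}$ lies in $G_{l+l'}$ and has coordinates $[Y,Y']$ modulo $\g_{l+l'+\min(l,l')}$.
\end{itemize}
If $bs\in\Z$ for an integer $b\ge1$, we put $E=\Q_p(p^{1/b})$ and $\sa=\rho^\vee(p^s)\in T(E)$. Conjugation by $\sa$ takes $\Gamma$ into $G(\mathcal O_E)$ and the $G_l$ into its principal congruence subgroups, where (F2) and (F3) become matrix identities. For $g\in\Gamma$ we write $\bar g\in G(\F_p)$ for the reduction of $\sa g\sa^{-1}$. The kernel of $g\mapsto\bar g$ is $G_{0+}$. Its image $\bar\Gamma$ is the group of $\F_p$-points of the connected reductive group generated by $T$ and the $x_\alpha$ with $s\hgt\alpha\in\Z$.

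\subsection{Compact approximation}
The character $\psi$ is trivial on $U_{r+}$. So it extends from $U_0$ to a character $\psi_s$ of
$$J_s=U_0\,G_{r+}=U_0\,B^-_{r+}$$
that is trivial on $G_{r+}$. Let $\HH_s$ be the space of $h\in C_c^\infty(G)$ with $h(jg)=\psi_s(j)h(g)$ for $j\in J_s$. For $h\in C_c^\infty(G)$ define a test function by
$$\mathcal Ih(g)=\int_Uh(ug)\overline{\psi(u)}\,du .$$
The next lemma is a version of Rodier's approximation~\cite{Ro}. Its geometric analogue is due to Raskin~\cite{Ra}, and the related depth filtration of the $p$-adic Gelfand-Graev representation is described in~\cite{RDZ}. We give a proof, since we need it for all $p$ and all $s\ge1$.

\begin{lemma}\label{isometry}
For $h,h'\in\HH_s$ we have $\langle\mathcal Ih,\mathcal Ih'\rangle=\Vol(U_0)\,\langle h,h'\rangle_{L^2(G)}$.
\end{lemma}
\begin{proof}
Here $s$ varies, so we write $U(s)$ for $U_0$. For $s'\ge s$ put
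$$\mathcal B(s')=\int_{U(s')}\overline{\psi(u)}\,\langle h(u\,\cdot),h'\rangle_{L^2(G)}\,du .$$
Then $\mathcal B(s)$ is the right hand side. The integrand has compact support and the groups $U(s')$ exhaust $U$, so $\mathcal B(s')$ is the left hand side for large $s'$. We show that $\mathcal B$ is constant.

Let $h_{s'}$ be the average of $\overline{\psi(u)}h(u\,\cdot)$ over $u\in U(s')$, and define $h'_{s'}$ likewise. We prove at the same time that $h_{s'},h'_{s'}\in\HH_{s'}$. The defining inequalities show that $s'\mapsto J_{s'}$ is a right-continuous step function, with jumps in a discrete set of rational numbers. We argue by induction over the jumps. Let $s'>s$ be a jump and let $s''$ be slightly smaller. Use the filtration attached to $s'$, with $r'=s'-1>0$. The same inequalities give
$$U(s'')=U_{0+},\qquad J_{s''}=U_{0+}B^-_{r'}\supset G_{r'},$$
and the restriction of $\psi_{s''}$ to $G_{r'}$ is the character $\theta\circ f$ of $G_{r'}/G_{r'+}\simeq\g_{r'}/\g_{r'+}$. In particular $h_{s''}$ is left-invariant by $G_{r'+}$. As $U_0$ normalises this group, $h_{s'}\in\HH_{s'}$, and similarly for $h'$.

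In the integral $\mathcal B(s')$ we may replace $h,h'$ by $h_{s''},h'_{s''}$. For $u\in U_0$, the functions $h_{s''}(u\,\cdot)$ and $h'_{s''}$ transform under $G_{r'}$ by $\theta\circ f\circ\Ad(u)$ and $\theta\circ f$. They are orthogonal unless these characters agree. Let $b$ be the denominator of $s'$. The map $p^{-r'}\Ad(\sa)$ identifies $\g_{r'}/\g_{r'+}$ with the part of $\g(\F_p)$ of height $\equiv1\bmod b$. The element $\bar u$ preserves heights modulo $b$, and $f$ vanishes on the other classes. So if the characters agree, then $\bar u$ fixes $f\in\g^*(\F_p)$, and Lemma~\ref{stab} gives $u\in U_{0+}$. Hence $\mathcal B(s')=\mathcal B(s'')$.
\end{proof}

\subsection{The decomposition}
From now on $s$ is given by~\eqref{defs}, and $E=\Q_p(\sqrt p)$. Put $K^-=K_p\cap B^-$. In each case $K_p=(K_p\cap U)K^-$ and $B^-_{r+}\subset K^-$. For instance, in case (B), an element $x_{-\alpha}(a)$ with $\alpha>0$ lies in $G_{r+}$ only if $v(a)>s\hgt\alpha+s-1\ge k-1$.

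Let $h$ be the function supported on $U_0K^-$ with $h(ub)=\psi(u)$ for $u\in U_0$ and $b\in K^-$. By the above, $h\in\HH_s$ and $\mathcal Ih=\Vol(U_0)\Phi_{K_p}$. The finite group $\Gamma/G_{r+}$ acts by left translation on the left-$G_{r+}$-invariant functions. Write $h=\sum_\tau h_\tau$, where $\tau$ runs over its irreducible representations and $\overline{h_\tau}$ is $\tau$-isotypic. The isotypic projectors commute with $J_s\subset\Gamma$, so $h_\tau\in\HH_s$. Put
$$\Phi_\tau=\Vol(U_0)^{-1}\mathcal Ih_\tau .$$
By Lemma~\ref{isometry}, $\Phi_{K_p}=\sum_\tau\Phi_\tau$ is an orthogonal decomposition, and
\begin{equation}\label{mass}
\frac{\|\Phi_\tau\|^2}{\|\Phi_{K_p}\|^2}=\frac{\|h_\tau\|^2}{\|h\|^2}.
\end{equation}
Since $h_\tau$ is supported in $\Gamma K_p$, property (1) of Proposition~\ref{decomp} holds.

Let $S_\mu(\tau)$ be the set of characters by which $\Z_p^\times$ acts, through $\mu$, on the $(\Gamma\cap V_\mu)$-fixed vectors of $\tau$. Put $S(\tau)=\bigcup_{\mu\in\MM}S_\mu(\tau)$. For $\varphi\in\pi$ and $g'$ away from $p$, unfolding gives
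$$\int_{U\backslash G}W_\varphi(gg')\overline{\mathcal Ih_\tau(g)}\,dg=W_{\varphi'}(g'),\qquad\varphi'=\pi_p(\overline{h_\tau})\varphi .$$
The vector $\varphi'$ is $\tau$-isotypic, so it vanishes unless $\pi_p$ contains $\tau$. Property (2) now follows from Lemma~\ref{central}(3).

The rest of the section is devoted to property (3).

\subsection{The defect of a type}
For an integer $d\ge0$ with $3d<r$, consider the abelian group
$$A_d=G_{r-d}/G_{r+}\simeq\g_{r-d}/\g_{r+}.$$
By (F3) it is central in $G_{d+}/G_{r+}$. Its characters have the form $Y\mapsto\theta(\langle X,Y\rangle)$ with $X\in\g^*$ and $\langle X,\g_{r+}\rangle\subset\Z_p$. We denote such a character simply by $X$, and we put
$$X^\natural=p^s\,X\circ\Ad(\sa^{-1}).$$
Checking on each weight space, one finds that $X^\natural\in\g^*(\mathcal O_E)$, and that the character determines the coordinates of $X^\natural$ up to elements of valuation greater than $d$. We call the character \emph{regular} if $v(D(X^\natural))\le d$, with $D$ as in Lemma~\ref{disc}. This condition is well defined and $\Gamma$-invariant.

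The characters of $A_d$ occurring in $\tau$ form one $\Gamma$-orbit. The \emph{defect} $d(\tau)$ is the least integer $d\ge0$ such that either $3d\ge r$, or $3d<r$ and these characters are regular.

\begin{lemma}\label{defect}
There are $C,\eta_0>0$ such that $\sum_{d(\tau)>d}\|h_\tau\|^2\le Cp^{-\eta_0(d+1)}\|h\|^2$ for all integers $d\ge0$.
\end{lemma}
\begin{proof}
The sum is empty unless $3d<r$. Let $\Xi$ be the set of non-regular characters of $A_d$. Write $h=\sum_Xh_X$ with $h_X(ag)=X(a)h_X(g)$ for $a\in A_d$, and put $h_\Xi=\sum_{X\in\Xi}h_X$. The sum to be estimated is at most $\|h_\Xi\|^2$. As $\Xi$ is $\Gamma$-stable, $h_\Xi$ lies in $\HH_s$. It is also right-$K^-$-invariant. So it agrees with $h_\Xi(1)h$ on the support of $h$, and
$$\|h_\Xi\|^2=\langle h_\Xi,h\rangle=\|h\|^2\sum_{X\in\Xi}h_X(1).$$
The numbers $h_X(1)$ are the Fourier coefficients of the restriction of $h$ to $A_d$. Let
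$$\cc=\bigoplus_{\alpha\in\Delta}\g_{-\alpha}\ \text{ in case (B)},\qquad\cc=\mathfrak t\ \text{ in case (U)},\qquad\cc=\mathfrak b^-\ \text{ in case (C)}.$$
An element of $B^-_{r-d}$ lies in $K^-$ if and only if its coordinates along $\cc$ lie in $\g_{r+}$. Indeed, for the other coordinates, having positive level already suffices. Hence on $A_d$ the function $h$ is $\theta\circ f$ times the indicator function of the subgroup where the $\cc$-component vanishes. Its Fourier coefficients form the uniform probability measure on the characters with
$$X^\natural=f+c,\qquad c\in\cc^*(\Z_p)\bmod p^{d+1}.$$
Therefore
$$\sum_{X\in\Xi}h_X(1)=\Vol\{c\in\cc^*(\Z_p):v(D(f+c))\ge d+1\}.$$
By Lemma~\ref{sublevel} it suffices to check that the polynomial $c\mapsto D(f+c)$, which depends on neither $p$ nor $k$, is not zero. Over $\C$ the Killing form identifies $f$ with a principal nilpotent element $\mathsf f\in\bigoplus_{\alpha\in\Delta}\g_{-\alpha}$. In cases (U) and (C), take $c$ corresponding to a regular element of $\mathfrak t$; then $\mathsf f+c$ is conjugate to $c$. In case (B), $\cc^*$ is identified with $\bigoplus_{\alpha\in\Delta}\g_\alpha$, which contains the element $\mathsf e$ of a principal $\mathfrak{sl}_2$-triple $(\mathsf e,2\rho^\vee,\mathsf f)$. The sum $\mathsf e+\mathsf f$ is conjugate to $2\rho^\vee$, which is regular semisimple.
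\end{proof}

\subsection{Types of small defect admit few characters}
Fix $\mu\in\MM$ and drop it from the notation $M_\mu,V_\mu,\vv_\mu$. We compute in the group algebra of $\Gamma/G_{r+}$. The following intertwining argument is of the kind used in the theory of covers~\cite{BK}.

\begin{lemma}\label{intertwine}
Let $3d<r$, and let $X$ be a regular character of $A_d$ that is trivial on $V_{r-d}$. Let $e$ be the product of the commuting idempotents attached to $X$ and to the trivial character of $V_{d+}$. Then $e\,u\,e=0$ for all $u\in V^-_{d+}\setminus V^-_{r-2d}$.
\end{lemma}
\begin{proof}
We may choose the representative $X\in\g^*$ to vanish on $\vv$. Let $Y\in\vv^-$ be the coordinates of $u$ and let $l$ be its level, so that $d<l<r-2d$. The vector $Y^\natural=p^{-l}\Ad(\sa)Y$ is primitive in $\vv^-(\mathcal O_E)$. By Lemma~\ref{disc}(2) we have $v(D_\mu(X^\natural))\le d$. Hence there is a root $\alpha$ of $V$ with
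$$j:=v\big(\langle X^\natural,[e_\alpha,Y^\natural]\rangle\big)\in[0,d].$$
Now $\langle X,[e_\alpha,Y]\rangle=p^{\,l+s\hgt\alpha-s}\langle X^\natural,[e_\alpha,Y^\natural]\rangle$. Choose $a\in\Q_p$ with $\langle X,[ae_\alpha,Y]\rangle=1/p$. Then $ae_\alpha$ has level $r-l-j>d$, so $x=x_\alpha(a)\in V_{d+}$. By (F3), the commutator $z=xux^{-1}u^{-1}$ lies in $G_{r-d}$ and has coordinates $[ae_\alpha,Y]$ modulo $\g_{r+}$. Thus
$$e\,u\,e=e\,xu\,e=e\,z\,ux\,e=\theta_p(1/p)\,e\,u\,e,$$
and $\theta_p(1/p)\neq1$.
\end{proof}

\begin{lemma}\label{few}
We have $|S(\tau)|\le Cp^{Cd(\tau)}$.
\end{lemma}
\begin{proof}
It suffices to bound $|S_\mu(\tau)|$. Put $d=d(\tau)$. We use twice that, for an idempotent $e$ in a group algebra $\mathcal A$ and a simple $\mathcal A$-module $\sigma$, the $e\mathcal Ae$-module $e\sigma$ is zero or simple.

\emph{Case 1: $d\ge1$ and $3d\ge r$.} The characters in $S_\mu(\tau)$ are trivial on $1+p^{\lfloor r\rfloor+1}\Z_p$, so there are at most $p^{3d+1}$ of them.

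\emph{Case 2: $d\ge1$ and $3d<r$.} Let $\sigma$ be an irreducible constituent of $\tau|_{G_{d+}}$ with a non-zero $V_{d+}$-fixed vector. The group $A_d$ acts on $\sigma$ by a regular character $X$ trivial on $V_{r-d}$. With $e$ as in Lemma~\ref{intertwine}, the space of $V_{d+}$-fixed vectors is $e\sigma$. We have $G_{d+}=V_{d+}M_{d+}V^-_{d+}$, and $M_{d+}$ commutes with $e$. So by Lemma~\ref{intertwine}, $e\,\C[G_{d+}/G_{r+}]\,e$ is spanned by the elements $e\,mu\,e$ with $m\in M_{d+}$ and $u\in V^-_{r-2d}$. For $a\in1+p^{2d+1}\Z_p$, the element $\mu(a)$ commutes with $e$ and $m$, and by (F3) it commutes with $u$ modulo $G_{r+}$. Hence it acts on $e\sigma$ by a scalar.

Thus each $\sigma$ accounts for a single restriction to $1+p^{2d+1}\Z_p$ of characters in $S_\mu(\tau)$. By Clifford's theorem the number of classes $\sigma$ is at most $[\Gamma:G_{d+}]\le p^{(2d+1)\dim G}$. So $|S_\mu(\tau)|\le p^{(2d+1)(\dim G+1)}$.

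\emph{Case 3: $r=0$.} Here $s=1$ and $\tau$ is a representation of $G(\F_p)$. Any $\chi\in S_\mu(\tau)$ is the pull-back by $\mu$ of the central character of a cuspidal pair $(M',\sigma)$ in the cuspidal support of $\tau$, with $T\subset M'\subset M$. By Harish-Chandra theory~\cite{DM}, such pairs lie in one $\WW$-orbit. So $|S_\mu(\tau)|\le|\WW|$.

\emph{Case 4: $r>0$ and $d=0$.} Write $\tau=\bigoplus_X\tau[X]$ under $A_0$. We identify a character $X$ of $A_0$ with the reduction $\bar X$ of $X^\natural$. By Lemma~\ref{disc}(3) we may view $\bar X$ as a regular semisimple element of $\g(\F_p)$ whose centraliser $Z(\bar X)$ is a maximal torus. It is an eigenvector of $\iota=\Ad\rho^\vee((-1)^{2s})$.

Let $\chi\in S_\mu(\tau)$, with corresponding vector $\xi=\sum_X\xi_X$, and choose $X$ with $\xi_X\ne0$. As $V_r$ fixes $\xi$, we have $\bar X\in\operatorname{Lie}P_\mu$. Since $\bar X$ is regular semisimple, a unique element of $V(\overline\F_p)$ conjugates it into $\operatorname{Lie}M$. By uniqueness this element is rational and fixed by $\iota$, so it lifts to $\Gamma\cap V$, which fixes $\xi$. We may therefore assume that $\bar X\in\operatorname{Lie}M$. Then $\mu$ fixes $X$. With $e$ as in Lemma~\ref{intertwine}, $\xi_X$ is a $\chi$-eigenvector in the space $e\tau$ of $V_{0+}$-fixed vectors of $\tau[X]$.

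The torus $Z(\bar X)$ contains the image of $\mu$, so it lies in $M$. Moreover $\Gamma\cap M$ maps onto $\bar\Gamma\cap M(\F_p)$, since the latter is generated by $T(\F_p)$ and root subgroups. So the stabiliser of $X$ in $\Gamma$ is contained in $(\Gamma\cap M)G_{0+}$. We have $ege=0$ unless $g$ is in this stabiliser. Also $V_r^-$ acts on $e$ by scalars. By Lemma~\ref{intertwine}, $e\,\C[\Gamma/G_{r+}]\,e$ is thus spanned by elements $eme$ with $m\in\Gamma\cap M$. Hence $\mu(\Z_p^\times)$ acts on $e\tau$ by a single character $\chi_X$, and $\chi=\chi_X$.

It remains to count the $\chi_X$. Fix one character $X_0$ occurring in $\tau$. If $X=gX_0$ with $g\in\Gamma$ and $\bar X\in\operatorname{Lie}M$, then $\bar g^{-1}\mu\bar g$ is a cocharacter of $Z(\bar X_0)$ that is $G$-conjugate to $\mu$. There are at most $|\WW|$ such cocharacters. If $g_1$ and $g_2$ give the same one, then $\bar g_2\bar g_1^{-1}$ lies in $M$ and lifts to some $m\in\Gamma\cap M$. This $m$ maps $\tau[g_1X_0]$ onto $\tau[g_2X_0]$, normalises $V_{0+}$ and commutes with $\mu$. So $\chi_{g_1X_0}=\chi_{g_2X_0}$, and $|S_\mu(\tau)|\le|\WW|$.
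\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{decomp}]
By~\eqref{mass} and Lemmas~\ref{defect} and~\ref{few}, for a suitable $C\ge1$ we have
$$\sum_\tau|S(\tau)|^\eta\frac{\|\Phi_\tau\|^2}{\|\Phi_{K_p}\|^2}\le C^{1+\eta}\sum_{d\ge0}p^{(C\eta-\eta_0)d}.$$
For $\eta=\eta_0/(2C)$ the right hand side is bounded independently of $p$ and $k$. This is property~(3).
\end{proof}

\end{document}
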